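\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sone}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title[Veronese webs of finite energy]{Veronese webs of finite energy, Loewner energy and the critical Cauchy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that three--dimensional Veronese webs, or equivalently Lorentzian hyper--CR Einstein--Weyl structures, carry a positive, conserved and scale--invariant energy. Their twistor transform obeys a Plancherel formula: this energy is the integral, over the spectral parameter, of the Loewner energy of a family of plane curves. We use the formula to solve the underlying quasilinear wave equation at the scaling--critical regularity. Compactly supported spacelike data of arbitrary finite energy have global weak solutions, the smooth flow is continuous in the energy norm, and the Cauchy problem is globally well posed on a dense $G_\delta$ set of finite energy data.
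\end{abstract}
\maketitle

\section{Introduction}
A Veronese web on a three--manifold is a one--parameter family of foliations by surfaces whose conormals sweep out a conic at every point \cite{GZ}. Zakharevich \cite{Zak} described these webs locally by the dispersionless Hirota equation
\be\label{hirota}
c_1u_1u_{23}+c_2u_2u_{31}+c_3u_3u_{12}=0,\qquad c_1+c_2+c_3=0,
\ee
and Dunajski and Kry\'nski \cite{DK} identified them with the Lorentzian Einstein--Weyl structures of hyper--CR type \cite{D}. The twistor constructions of \cite{Zak,DK} are local and real analytic, and \cite{DK} raises the question whether analyticity can be dispensed with. Our aim is to carry the construction down to the lowest regularity allowed by scaling, globally and for large data.

Equation (\ref{hirota}) is a quasilinear wave equation in $2+1$ dimensions, and its scale--invariant Sobolev class is $u\in H^2$. The general theory of Smith and Tataru \cite{ST} gives local solutions in $H^s$ for $s>2+\frac34$. For the timelike minimal surface equation, which has the same scaling, Ai, Ifrim and Tataru \cite{AIT} reached $s>2+\frac38$, and they remark that the scaling exponent had not been attained in any problem of this type. Hyper--CR structures are also governed by the Pavlov equation. Its inverse scattering transform \cite{MS} gives global solutions for small smooth data \cite{GSW}, and short--time solutions for large smooth data \cite{Wu}.

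In Section \ref{s_energy} we put the web in a gauge where the equations read $dn=*d\phi$, find the energy, and state the main result (Theorem \ref{main}). In Section \ref{s_twistor} we attach a family of plane curves to smooth Cauchy data, and recover the web from holomorphic discs, following the approach of LeBrun and Mason \cite{LM} and Nakata \cite{Nak}. In Section \ref{s_plancherel} we prove that the energy of the web is the integral of the Loewner energies of these curves (Theorem \ref{plancherel}). This identity plays the part which the nonlinear Plancherel theorem of \cite{NRT} plays for the Davey--Stewartson equation. In Section \ref{s_rough} it is used to prove Theorem \ref{main}.

\section{The energy of a Veronese web}\label{s_energy}
Let $\D$ be the unit disc, $\Sone$ its boundary, and $\av{\cdot}$ the mean over $\la\in\Sone$. We normalise the spectral parameter so that the real foliations correspond to $\la\in\Sone$. A Veronese web is then given, up to scale, by
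\[
{\bf e}(\la)=\theta+2\la n+\la^2\bar\theta,\qquad {\bf e}\wedge d{\bf e}=0\quad\mbox{for all }\la,
\]
where $(\re\theta,\im\theta,n)$ is a real coframe. The condition $\theta\wedge d\theta=0$ gives a conformal structure on the local space of integral curves of $\ker\theta$. Choose an isothermal coordinate $z=x+iy$ there, rescale ${\bf e}$ so that $|\theta|=|dz|$, and let $t$ be a primitive of $n$ along these curves. Thus every smooth web is locally of the form
\be\label{gauge}
\theta=e^{-i\phi}dz,\qquad n=dt+\re(\bar A\,dz),
\ee
with $\phi$ real and $A$ complex. The Einstein--Weyl conformal class contains $h=dx^2+dy^2-n^2$. This gauge is adapted to one of the shear--free, divergence--free geodesic congruences of \cite{CP,D}; compare the $\mathrm{Diff}(S^1)$ Hitchin equations in \cite{Cal}.

We identify $\C$ with $\R^2$, so that $\nabla=\p_x+i\p_y$, $A\cdot A'=\re(\bar AA')$, $A\times A'=\im(\bar AA')$ and $\curl A=\p_x\im A-\p_y\re A$. Put
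\[
q=\nabla\phi-\phi_tA,\qquad dV=dt\wedge dx\wedge dy .
\]
Then
\begin{align*}
d\phi&=\phi_t\,n+\re(\bar q\,dz),\qquad d\theta=e^{-i\phi}(q\,dx\wedge dy-i\phi_t\,n\wedge dz),\\
dn&=(\curl A-A\times A_t)\,dx\wedge dy+n\wedge\re(\bar A_t\,dz).
\end{align*}
The coefficients of $\la$ and $\la^2$ in ${\bf e}\wedge d{\bf e}$ are $2e^{-i\phi}(q+iA_t)\,dV$ and $4(\curl A-A\times A_t-\phi_t)\,dV$. That of $\la^3$ is conjugate to the first, and the others vanish. Hence (\ref{gauge}) is a Veronese web if and only if
\be\label{system}
A_t=i(\nabla\phi-\phi_tA),\qquad \phi_t=\curl A-A\times A_t .
\ee
Equivalently
\be\label{dn}
dn=\phi_t\,dx\wedge dy+n\wedge\im(\bar q\,dz)=*_h\,d\phi .
\ee
So $\phi$ solves the wave equation of $h$, and is at the same time the source of $h$. The unknowns $(\phi,A)$ scale like $\nabla u$ in (\ref{hirota}).

Define the energy two--form
\[
\E=(\phi_t^2+|q|^2)\,dx\wedge dy+2\phi_t\,n\wedge\im(\bar q\,dz).
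\]
We shall see that it is closed. On a graph over the $z$--plane we have $n=\re(\bar a\,dz)$ for some function $a$, and the graph is spacelike if $|a|<1$. If $\hat\phi$ is the restriction of $\phi$ to the graph, then $\nabla\hat\phi=q+\phi_ta$ and
\be\label{density}
\E=(\phi_t^2+|q|^2+2\phi_t\,a\cdot q)\,dx\wedge dy=\big(|\nabla\hat\phi|^2+(1-|a|^2)\phi_t^2\big)\,dx\wedge dy .
\ee
On $\Sigma=\{t=0\}$ we have $a=A$, and (\ref{system}) gives $(1-|A|^2)\phi_t=\curl A-A\cdot\nabla\phi$. The energy of the Cauchy data $(\phi,A)|_\Sigma$ is therefore
\be\label{energy}
E=\int_\Sigma\E=\int_\C\Big(|\nabla\phi|^2+\frac{(\curl A-A\cdot\nabla\phi)^2}{1-|A|^2}\Big)dx\,dy .
\ee
It is invariant under dilations of $z$.

\subsubsection*{The Cauchy problem}
Fix any $R>0$ and $k<1$, and put $K=\{|z|\le R\}$. Let $\X$ be the set of pairs $(\phi,A)$ on $\C$ which vanish outside $K$ and satisfy
\[
\phi\in H^1(\C),\qquad |A|\le k,\qquad \curl A\in L^2(\C).
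\]
It is complete in the norm $\|\nabla\phi\|_{L^2}+\|A\|_{L^2}+\|\curl A\|_{L^2}$, and $E$ is continuous on it. By dilation and mollification, the set $\X^\infty$ of its smooth elements is dense.

Let $\Y$ be the Fr\'echet space of pairs $(\phi,A)$ on $\C\times\R$ which belong to $H^1([-T,T];L^2(\C))$ for every $T$. Since $|A_t|=|q|$ on solutions, its seminorms control the spacetime integral of the energy density $\phi_t^2+|q|^2$. The products in (\ref{system}) are locally integrable for elements of $\Y$. We call a distributional solution in $\Y$ a \emph{finite energy solution}.

We shall construct a global smooth solution $S(d)$ for each $d\in\X^\infty$. A \emph{limit solution} with data $d\in\X$ is a weak limit in $\Y$ of a sequence $S(d_j)$, where $d_j\in\X^\infty$ and $d_j\to d$ in $\X$.

\begin{theo}\label{main}
{\rm (a)} Every $d\in\X$ has a limit solution. Every limit solution with data $d$ is a finite energy solution of {\rm(\ref{system})} on $\C\times\R$. It equals $d$ at $t=0$, vanishes for $|z|>R+|t|$, and satisfies, with an absolute constant $C$,
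\be\label{bound}
\int_{-T}^T\!\int_\C(\phi_t^2+|A_t|^2)\,dx\,dy\,dt\le 4E\big(T+CR(1+\sqrt E)\big).
\ee

{\rm (b)} The map $S:\X^\infty\to\Y$ is continuous for the topology of $\X$.

{\rm (c)} There is a dense $G_\delta$ set $\X^*\subset\X$, containing $\X^\infty$, such that each $d\in\X^*$ has exactly one limit solution $S(d)$. If $d_j\in\X$ and $d_j\to d\in\X^*$, then any limit solutions with data $d_j$ converge to $S(d)$ strongly in $\Y$.
\end{theo}

No smallness of $E$ is assumed. Uniqueness is meant among limits of smooth solutions, as in \cite{AIT}, and we do not know whether $\X^*=\X$. The theorem concerns the gauge (\ref{gauge}): we do not claim that rough solutions can be written in the coordinates of (\ref{hirota}).

\section{Conformal welding and twistor discs}\label{s_twistor}
In this Section and the next the data belong to $\X^\infty$.

\subsubsection*{From Cauchy data to curves}
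On $\Sigma$ the web must restrict to
\[
{\bf e}_0(\la)=(e^{-i\phi}+\la\bar A)\,dz+\la(A+\la e^{i\phi})\,d\bar z .
\]
Outside $K$ this is $d\zeta$, where $\zeta=z+\la^2\bar z$. For $\la\in\D$,
\be\label{jac}
\begin{split}
|e^{-i\phi}+\la\bar A|^2-|\la|^2|A+\la e^{i\phi}|^2&=(1-|\la|^2)\big(1+|\la|^2+2\re(\la e^{i\phi}\bar A)\big)\\
&\ge(1-k)(1-|\la|^2).
\end{split}
\ee
By the Ahlfors--Bers theorem \cite{AB} there is a unique diffeomorphism $\Psi(\la,\cdot)$ of $\C$ such that
\[
d\Psi=f\,{\bf e}_0(\la)\quad\mbox{for some function }f,\qquad \Psi-\zeta\to0\quad\mbox{as }z\to\infty .
\]
It is holomorphic in $\la$, and $\Psi(0,z)=z$. Outside $K$ we have $\Psi=G_\la(\zeta)$, where $G_\la(\zeta)=\zeta+O(1/\zeta)$ is holomorphic in $(\la,\zeta)$. As $G_\la$ is univalent on $|\zeta|>2R$, the values it omits there have modulus at most $4R$. Together with the maximum principle this gives
\be\label{6R}
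|\Psi-\zeta|\le 6R\quad\mbox{on }\D\times\C .
\ee

Now let $\la\in\Sone$, and write $z=\la(\xi/2+i\sigma)$ with $\xi,\sigma$ real. The form ${\bf e}_0/\la$ is real. Its kernel is spanned by the nowhere vanishing vector field $V_\la=i(A+\la e^{i\phi})$, which equals $\p_\sigma$ outside $K$. By the Poincar\'e--Bendixson theorem no half--orbit stays in $K$, so every orbit runs from $\sigma=-\infty$ to $\sigma=+\infty$. Let $\xi_\pm(z)$ be the values of $\xi$ at the two ends of the orbit through $z$. These functions are smooth in $(\la,z)$, and $d\xi_\pm$ are positive multiples of ${\bf e}_0/\la$. The \emph{holonomy} $\kappa_\la$, defined by $\xi_+=\kappa_\la(\xi_-)$, is an increasing diffeomorphism of $\R$ which is the identity outside $[-2R,2R]$.

Let $g=g_\la$ be the conformal welding of $\kappa_\la$. This is the univalent function $g(\xi)=\xi+O(1/\xi)$ on $\C\setminus[-2R,2R]$ whose restrictions $g_\pm$ to the upper and lower half--planes extend to smooth embeddings of the closed half--planes, with
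\[
g_+\circ\kappa_\la=g_-\quad\mbox{on }\R .
\]
It depends smoothly on $\la$. Indeed, $\kappa_\la$ extends, smoothly in $\la$, to a diffeomorphism of the closed upper half--plane which is the identity off a compact set and whose $\bar\p$--derivative vanishes to infinite order on $\R$. Its Beltrami coefficient, extended by zero, is smooth, and the normalised solution of the Beltrami equation restricts to $g_+\circ\kappa_\la$ and $g_-$.

The \emph{welding curves} of the data are
\[
\gamma_\la=\la\,g_-(\R),\qquad\la\in\Sone .
\]
Let $\log g'$ be the branch which vanishes at infinity. The angle between the tangent of $\gamma_\la$ and the direction $\la$ is $\alpha(\la,\la g_\pm(\xi))=\im\log g_\pm'(\xi)$.

The next Lemma is the counterpart of the relation between complex and real eigenfunctions in \cite{GSW,Wu}, where the welding appears as a shifted Riemann--Hilbert problem.

\begin{lem}\label{boundary}
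The function $\Psi$ extends smoothly to $\overline\D\times\C$. For $\la\in\Sone$ we have $\Psi(\la,z)=\la g_\pm(\xi_\pm(z))$, and $\bar\la G_{r\la}(\la\xi)\to g_\la(\xi)$ off $[-2R,2R]$ as $r\to1$. Moreover $f=e^L$ with $L$ smooth on $\overline\D\times\C$, $L(0,z)=i\phi(z)$, and $\im L=\alpha(\la,\Psi)$ for $\la\in\Sone$.
\end{lem}
\begin{proof}
Fix $\la\in\Sone$ and put $\Psi_r=\Psi(r\la,\cdot)$. If $U$ is bounded, then $\Psi_r(U)$ has bounded area by (\ref{6R}), so (\ref{jac}) gives $\int_U|f|^2=O((1-r)^{-1})$. Since ${\bf e}_0(r\la)(V_\la)=O(1-r)$, we obtain $\int_U|V_\la\Psi_r|^2\to0$.

Take a sequence $r\to1$ along which $\Psi_r\to P$ weak$^*$ in $L^\infty_{loc}$, and $\bar\la G_{r\la}(\la\xi)\to\tilde g(\xi)$ locally uniformly off $[-2R,2R]$. Then $P$ is constant along the orbits of $V_\la$. For $\pm\sigma>R$ we have
\[
\Psi_r=G_{r\la}\big(\la\big[\tfrac12(1+r^2)\xi+i(1-r^2)\sigma\big]\big).
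\]
For fixed $\sigma$ this is holomorphic in the half--plane $\pm\im\xi\ge0$, and is within $6R$ of a linear function there. Bounded convergence of holomorphic functions in a half--plane implies weak$^*$ convergence of their boundary values. Hence $P=\la\tilde g_\pm(\xi)$ for $\pm\sigma>R$, and so $\tilde g_+\circ\kappa_\la=\tilde g_-$ almost everywhere.

The function $\tilde g\circ g^{-1}$ is thus locally bounded and holomorphic off a smooth curve, with equal boundary values from the two sides. It is therefore entire, and by its normalisation it is the identity. So $\tilde g=g$ and $P=\la g_\pm(\xi_\pm)$, whatever the sequence.

For any test function $\beta$, the bounded holomorphic function $\la\mapsto\int\Psi\beta$ is the Poisson integral of its radial limits. Hence $\Psi(\cdot,z)$ is the Poisson integral of $\la g_\pm(\xi_\pm(z))$, which is smooth on $\Sone\times\C$. This proves smoothness up to the boundary.

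The function $f=\Psi_z/(e^{-i\phi}+\la\bar A)$ has no zeros for $\la\in\D$, equals $e^{i\phi}$ at $\la=0$, and is a positive multiple of $g_\pm'(\xi_\pm)$ for $\la\in\Sone$. So $L$ exists, and $\im L-\alpha\in2\pi\mathbb Z$ is constant in $z$. For $z$ a large positive multiple of $\la$, the value $f(r\la,z)$ is close to $1$ for all $r\in[0,1]$. The constant is therefore zero.
\end{proof}

\subsubsection*{From curves to webs}
Let $M$ be the set of holomorphic functions $\psi$ on $\D$, smooth on $\overline\D$, with $\psi(\la)\in\gamma_\la$ for all $\la\in\Sone$. For $\psi\in M$ let $L$ be the holomorphic function with
\[
\im L=\alpha(\la,\psi(\la))\quad\mbox{on }\Sone,\qquad\re L(0)=0,
\]
and put $f=e^L$. The tangent line of $\gamma_\la$ at $\psi(\la)$ is $\la f\,\R$. The linearised boundary condition is therefore given by the operator $\delta\psi\mapsto\im(\delta\psi/\la f)$. This operator is surjective in H\"older spaces, and its kernel consists of the functions $f(v+2\la m+\la^2\bar v)$ with $v\in\C$, $m\in\R$. By the implicit function theorem $M$ is a smooth three--manifold, with a coframe $(\theta,n)$ defined by
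\be\label{dpsi}
d\psi(\la)=e^{L(\la)}\,(\theta+2\la n+\la^2\bar\theta)=f\,{\bf e}(\la).
\ee
As $f{\bf e}$ is exact, ${\bf e}$ is a Veronese web. Define functions on $M$ by
\[
\psi=z+\la\chi+O(\la^2),\qquad L=i\phi+\la B+O(\la^2).
\]
The first two orders of (\ref{dpsi}) give
\be\label{dchi}
\theta=e^{-i\phi}dz,\qquad d\chi=B\,dz+2e^{i\phi}n .
\ee

To find the fibres of $z:M\to\C$ we use the following theorem of \v Snirel'man \cite{Sn} and Forstneri\v c \cite{For}.

\smallskip
\emph{Let $c_\la$, $\la\in\Sone$, be a smooth family of smooth Jordan curves which surround the origin. The zero--free holomorphic functions $W\in C^\infty(\overline\D)$ with $W(\la)\in c_\la$ on $\Sone$ form a smooth family parametrised by a circle, and their graphs over $\overline\D$ are pairwise disjoint.}
\smallskip

Fix $z$. For $\psi\in M$ with $\psi(0)=z$ put
\be\label{W}
w=\frac{\psi-z-\la^2\bar z}{\la},\qquad W=\frac{w+7iR}{w-7iR}.
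\ee
Then $w$ is holomorphic and $w(0)=\chi$. Its boundary values lie on the curves $g_-(\R)-2\re(\bar\la z)$, which by (\ref{6R}) are contained in the strip $|\im w|\le6R$. So $w$ maps $\overline\D$ into this strip, and $1/13\le|W|\le13$.

The M\"obius map in (\ref{W}) takes these curves, completed at infinity, to Jordan curves $c_\la$ which surround $0$ and pass through $1$. They form a smooth family, because $g-\xi$ is holomorphic at infinity. One solution of the boundary problem for $c_\la$ is $W\equiv1$. The others omit the value $1$, and so correspond bijectively to the points of the fibre. Hence each fibre is a line, and $\chi$ embeds it properly in $\C$.

\begin{prop}\label{smooth}
For every $d\in\X^\infty$ the web on $M$ defines a smooth solution $S(d)$ of {\rm(\ref{system})} on $\C\times\R$ with data $d$. In the region $|z|>R+|t|$ we have $\phi=A=0$, and $B$ is a function of $z$ which tends to zero at infinity.
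\end{prop}
\begin{proof}
Consider the vector field on which $\theta=0$ and $n=1$. It is tangent to the fibres, and by (\ref{dchi}) it moves $\chi$ with speed $2$. It is therefore complete. By Lemma \ref{boundary}, $z\mapsto\Psi(\cdot,z)$ is a section of $M\to\C$, along which the two definitions of $L$ agree and ${\bf e}$ pulls back to ${\bf e}_0$. Let $t$ be the flow time from this section. Then $(z,t)$ are global coordinates on $M$, the coframe has the form (\ref{gauge}), and the data at $t=0$ are $d$.

If $|z|>R+|t|$, then the point $z+2t\la/(1+|\la|^2)$ lies outside $K$ for all $\la\in\overline\D$. So
\[
\la\longmapsto\Psi\Big(\la,\,z+\frac{2t\la}{1+|\la|^2}\Big)=G_\la(z+2\la t+\la^2\bar z)
\]
belongs to $M$. It lies over $z$ and has $\chi=\chi(z,0)+2t$. By (\ref{dchi}) and continuity in $t$, it is the point with coordinates $(z,t)$, and $\phi=0$ there. Now (\ref{system}) gives $A=0$. Finally (\ref{dchi}) shows that $\chi(z,0)$ is holomorphic outside $K$, with derivative $B$, and $|\chi(z,0)|\le6R$ by (\ref{6R}).
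\end{proof}

\section{The Plancherel formula}\label{s_plancherel}
The Loewner energy of a Jordan curve is a non--negative M\"obius invariant which vanishes only on circles and lines. It is a multiple of the universal Liouville action of Takhtajan and Teo \cite{TT}, and it is finite exactly on Weil--Petersson quasicircles. By a theorem of Wang \cite{Wang}, the Loewner energy of $\gamma_\la$ is
\be\label{loewner}
I(\la)=\frac1\pi\int_{\C\setminus\R}\Big|\frac{g_\la''}{g_\la'}\Big|^2 ,
\ee
the integral being taken with respect to area. The reader may regard this as the definition.

\begin{theo}\label{plancherel}
On the solution $S(d)$ we have the pointwise identity
\be\label{local}
\E=\av{\,d\im L\wedge d\re L\,}.
\ee
In particular $\E$ is closed. The energy {\rm(\ref{energy})} of the data is
\be\label{trace}
E=\frac12\int_0^{2\pi}I(e^{i\vartheta})\,d\vartheta=\pi\av{I}.
\ee
\end{theo}
\begin{proof}
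Differentiating (\ref{dpsi}) gives $dL\wedge{\bf e}+d{\bf e}=0$. Taking the coefficient of $\la$ and using (\ref{dn}), we find
\be\label{dB}
dB\wedge\theta=-2i\,d\phi\wedge n-2\,dn=2i\bar q\,n\wedge dz-2\phi_t\,dx\wedge dy .
\ee
In particular
\be\label{Bt}
B_t=2ie^{i\phi}\bar q .
\ee

For $\la\in\Sone$ write $\alpha=\im L$. The form $\varepsilon={\bf e}/\la=\bar\la\theta+2n+\la\bar\theta$ is real, so
\[
d\alpha\wedge\varepsilon=0,\qquad \varepsilon\wedge d\re L=d\varepsilon .
\]
The first relation says that $d\alpha=\frac12\alpha_t\varepsilon$. Hence
\[
d\alpha\wedge d\re L=\tfrac12\alpha_t\,d\varepsilon .
\]
The right hand side is linear in $\alpha_t$, and $d\varepsilon$ has only three Fourier modes in $\la$. Since $L_t$ is holomorphic, $\av{\alpha_t}=\phi_t$ and $\av{\bar\la\alpha_t}=B_t/2i=e^{i\phi}\bar q$. Therefore
\[
\av{d\alpha\wedge d\re L}=\phi_t\,dn+\re(e^{i\phi}\bar q\,d\theta).
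\]
By (\ref{dn}) and the formula for $d\theta$, this is $\E$.

Now fix $\la\in\Sone$ and restrict to $\Sigma$, where $d\varepsilon$ vanishes outside $K$. Apply Stokes' theorem to a rectangle $|\xi|\le\rho$, $|\sigma|\le2R$ with $\rho>2R$. On the sides $\xi=\pm\rho$ the function $L$ is constant. On the sides $\sigma=\pm2R$ it equals $F_\pm(\xi)$, where $F=\log g'=O(\xi^{-2})$. Letting $\rho\to\infty$, and applying Green's formula in each half--plane, we obtain
\[
\int_\Sigma d\alpha\wedge d\re L=\int_\R\im F_-\,d\re F_--\int_\R\im F_+\,d\re F_+=\int_{\C\setminus\R}|F'|^2=\pi I(\la).
\]
Averaging over $\la$ gives (\ref{trace}).
\end{proof}

\subsubsection*{{\bf Example. Flow lines in the plane}}
Take $A=0$ and any $\phi\in C_c^\infty(\C)$. For each angle $\vartheta$, weld the holonomy of the flow lines of the unit vector field $e^{i(\phi+\vartheta)}$, and let $I_\vartheta$ be the Loewner energy of the resulting curve. Then (\ref{trace}) reads
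\[
\frac1\pi\int_\C|\nabla\phi|^2\,dx\,dy=\frac1{2\pi}\int_0^{2\pi}I_\vartheta\,d\vartheta .
\]
To second order in $\phi$ this is the Plancherel formula for the Radon transform. A related identity of Viklund and Wang \cite{VW} bounds the Loewner energy of a single flow line by the left hand side. Their curves are the flow lines themselves, and not the weldings of the holonomy.

\subsubsection*{A time function}
The surfaces $t=\mathrm{const}$ need not be spacelike, so conservation of $E$ does not by itself bound the solution. The welding curves supply a better time. Define the arclength parameter on $\gamma_\la$ by
\[
s_\la(\la g_-(\xi))=\xi+\int_{-\infty}^\xi(|g_-'|-1),
\]
and put
\[
\tau=\tfrac12\av{s_\la(\psi(\la))},\qquad Q=\av{\,|f|\,|q-\phi_t\la e^{i\phi}|^2\,}.
\]
These are smooth functions on $M$. Below, $C$ denotes absolute constants.

\begin{prop}\label{time}
We have $\tau_t\ge1$ and $|\tau-t|\le C_0$, where $C_0=CR(1+\sqrt E)$. The level sets of $\tau$ are spacelike graphs over $\C$, and each carries the energy $E$. Moreover $Q\ge\max(\phi_t^2,|q|^2)$, and for every non--negative function $\rho$,
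\be\label{flux}
\int_M\rho(\tau)\,Q\,dV=E\int_\R\rho .
\ee
\end{prop}
\begin{proof}
We have $|g-\xi|\le6R$, so the Cauchy estimates give $|g'-1|\le CR^2/|\xi|^2$ for $|\xi|\ge3R$. Let $\Omega$ be the rectangle $|\re\xi|<3R$, $-3R<\im\xi<0$. Its image under $g$ has area at most $CR^2$. Integrating $g''$ vertically and using the Cauchy--Schwarz inequality,
\be\label{length}
\int_\R|g_-'-1|\le CR+\int_\Omega|g'|\Big|\frac{g''}{g'}\Big|\le CR\big(1+\sqrt{I(\la)}\big).
\ee
Hence
\be\label{arc}
|s_\la(\psi(\la))-\re(\bar\la\psi(\la))|\le CR\big(1+\sqrt{I(\la)}\big).
\ee
Now $\av{\bar\la\psi}=\chi$, so the Plancherel formula gives $|\tau-\frac12\re\chi|\le CR(1+\sqrt E)$. Since $|\chi|\le6R+2|t|$, we get $|\tau|\le|t|+C_0$.

By (\ref{dpsi}), the differential of $s_\la(\psi(\la))$ is $|f|\varepsilon$. Thus
\[
d\tau=\av{\,|f|\,(n+\re(\bar\la\theta))\,}.
\]
This covector is timelike, being an average of null covectors with different directions. As $\av{\log|f|}=\re L(0)=0$, Jensen's inequality gives $\tau_t=\av{|f|}\ge1$. Combined with $|\tau|\le|t|+C_0$, this yields $|\tau-t|\le C_0$. So the level sets are spacelike graphs on which $t$ is bounded. The form $\E$ is closed and vanishes for $|z|>R+|t|$, so its integral over each of them is $E$.

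A direct computation gives
\[
\E\wedge(n+\re(\bar\la\theta))=|q-\phi_t\la e^{i\phi}|^2\,dV .
\]
Hence $\E\wedge d\tau=Q\,dV$, which proves (\ref{flux}). Finally, by Jensen's inequality and Jensen's formula,
\[
Q\ge\exp\av{\log|f|+\log|q-\phi_t\la e^{i\phi}|^2}=\max(\phi_t^2,|q|^2).\qedhere
\]
\end{proof}

Taking for $\rho$ the indicator function of $[-T-C_0,T+C_0]$ proves (\ref{bound}) for $S(d)$.

We also note that $S(d)$ is the only smooth solution on $\C\times\R$ with data $d$. If $(\phi+\delta\phi,A+\delta A)$ is another, and $D=\nabla-A\p_t$, then
\[
\delta A_t=iD\,\delta\phi+O(|\delta A|),\qquad\delta\phi_t=D\times\delta A+O(|\delta A|).
\]
This is a linear symmetric hyperbolic system with the light cones of $h$. The usual energy estimate applies in the region bounded by $\Sigma$, a level set of $\tau$ and a large cone $|z|+|t|=\mathrm{const}$, and it shows that the difference vanishes.

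\section{Solutions of finite energy}\label{s_rough}
We now prove Theorem \ref{main}. Throughout, $d_j\in\X^\infty$ converges to $d$ in $\X$, and the subscript $j$ marks objects built from $d_j$. The energies $E_j$ converge to $E$, so the constant $C_0$ may be taken independent of $j$. We pass to subsequences without changing notation.

\subsubsection*{Existence}
By (\ref{bound}) the solutions $(\phi_j,A_j)$ are bounded in $\Y$, so a subsequence converges weakly to some $(\phi,A)$. The initial values, the support and the estimate (\ref{bound}) pass to the limit. It remains to show that the limit solves (\ref{system}).

We first prove that $\phi_j$ and $B_j$ are precompact in $L^2_{loc}$. On a graph where $n=\re(\bar a\,dz)$, equation (\ref{dB}) shows that the restriction $\hat B$ of $B$ satisfies
\be\label{dbarB}
\p_{\bar z}\hat B=ie^{i\phi}(\phi_t+\bar qa).
\ee
If $t$ is bounded on the graph, then by Proposition \ref{smooth} the right hand side has compact support and $\hat B$ is its Cauchy transform.

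On a level set of $\tau_j$ we have $|a|<1$. By (\ref{density}), both $\nabla\hat\phi_j$ and $\p_{\bar z}\hat B_j$ have $L^2$ norm at most $\sqrt{E_j}$ there. Their supports are uniformly bounded when the level is bounded, so $\hat\phi_j$ and $\hat B_j$ are bounded in $L^4_{loc}$. Since $\p_t\tau_j\ge1$ and $|\tau_j-t|\le C_0$, integration over the levels shows that $\phi_j$ and $B_j$ are bounded in $L^4_{loc}(\C\times\R)$.

Next, $\p_t\phi_j$ and $\p_tB_j$ are bounded in $L^2_{loc}$, by (\ref{bound}) and (\ref{Bt}). The functions $\nabla\phi_j=q_j+A_j\p_t\phi_j$ are bounded in $L^1_{loc}$. So are the functions $\p_{\bar z}B_j$, by (\ref{dbarB}) on the graphs $t=\mathrm{const}$. Translation of the Cauchy kernel is continuous in $L^1_{loc}$, so the Kolmogorov--Riesz criterion gives precompactness of both sequences in $L^1_{loc}$. The $L^4$ bound upgrades this to $L^2_{loc}$. We may thus assume that $\phi_j\to\phi$ and $B_j\to B$ in $L^2_{loc}$ and almost everywhere.

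It follows that
\[
A_j\p_t\phi_j=\p_t(\phi_jA_j)-\phi_j\p_tA_j\longrightarrow A\phi_t
\]
in distributions, and in the same way $A_j\p_tB_j\to AB_t$. The first limit gives the first equation in (\ref{system}). So $q=\nabla\phi-\phi_tA=-iA_t$ is the weak limit of $q_j$, and (\ref{Bt}) holds in the limit.

The term $A\times A_t$ in the second equation needs more care. Let $d'$ be the exterior derivative in the $z$--plane, and put $\mathsf a=\re(\bar A\,dz)$ and $\mathsf q=\re(\bar q\,dz)$. Smooth solutions satisfy
\be\label{twisted}
d'(e^{i\phi}\mathsf a)=e^{i\phi}(\phi_t+\bar qA)\,dx\wedge dy=\Big(e^{i\phi}\phi_t+\frac{AB_t}{2i}\Big)dx\wedge dy .
\ee
Every term of the outer identity passes to the limit, so (\ref{twisted}) holds for $(\phi,A)$. We must remove the factor $e^{i\phi}$.

Put $m=e^{-i\phi}$, so that $d'm=-im\mathsf q+m_t\mathsf a$. Let a subscript $\delta$ denote the average over $[t,t+\delta]$. Integration by parts in time gives
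\begin{gather*}
d'm_\delta=(-im\mathsf q)_\delta+(\p_tm_\delta)\,\mathsf a+r_\delta,\\
r_\delta(t)=\frac1\delta\int_t^{t+\delta}\big(m(t+\delta)-m(t')\big)\,\mathsf a_t(t')\,dt' .
\end{gather*}
For almost every $z$ the function $m$ is continuous in $t$, and it is bounded. Hence $r_\delta\to0$ in $L^2_{loc}$. For fixed $\delta$ we have $|m_\delta|\le1$ and $d'm_\delta\in L^2_{loc}$. Mollifying $m_\delta$ in $z$ therefore justifies the product rule
\[
d'(m_\delta\,e^{i\phi}\mathsf a)=m_\delta\,d'(e^{i\phi}\mathsf a)+e^{i\phi}\big((-im\mathsf q)_\delta+r_\delta\big)\wedge\mathsf a ,
\]
in which the term $\p_tm_\delta$ has dropped out because $\mathsf a\wedge\mathsf a=0$. Letting $\delta\to0$, we get
\[
\curl A=\phi_t+\bar qA-i\,q\times A=\phi_t+q\cdot A=\phi_t+A\times A_t .
\]
This proves part (a).

\subsubsection*{Continuity in the energy norm}
Assume now that $d$ is smooth, and let objects without a subscript belong to $d$. It is enough to find a subsequence with $S(d_j)\to S(d)$ in $\Y$. We may assume that the data converge almost everywhere.

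\smallskip
\emph{Step 1: the curves converge.} The Beltrami coefficients converge almost everywhere, and they are uniformly elliptic for $\la$ in compact subsets of $\D$. So $\Psi_j\to\Psi$ locally uniformly on $\D\times\C$. In particular $\chi_j(z,0)\to\chi(z,0)$.

Let $\mathcal D$ be the Hilbert space of holomorphic functions $F$ on the complement of $[-2R,2R]$ which vanish at infinity, with $\|F\|^2=\int|F'|^2$. By Theorem \ref{plancherel}, the functions $F_j=\log g_j'$ have norm $\sqrt{E_j}$ in $L^2(\Sone;\mathcal D)$.

For fixed $|\zeta|>4R$, the holomorphic functions $\la\mapsto\log G'_{j,\la}(\zeta)$ are uniformly bounded and converge in $\D$. By Lemma \ref{boundary} their boundary values are $F_j(\la,\bar\la\zeta)$, and these converge weakly in $L^2(\Sone)$ to $F(\la,\bar\la\zeta)$, where $F=\log g'$. Such evaluations separate the elements of $L^2(\Sone;\mathcal D)$, so $F_j\to F$ weakly. The norms converge, so the convergence is strong. We may thus assume that $F_j(\la)\to F(\la)$ in $\mathcal D$ for almost every $\la$.

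Fix such a $\la$. Then $g_j'\to g'$ locally uniformly off the segment, and $g_j'$ is bounded in $L^2(\Omega)$. Hence
\[
g_j''-g''=g_j'(F_j'-F')+(g_j'-g')F'\longrightarrow0\quad\mbox{in }L^1(\Omega).
\]
As in (\ref{length}), the difference $g_{j,-}'-g_-'$ tends to zero in $L^1(\R)$. So, for almost every $\la$, the parametrisations $g_{j,-}$ and the corresponding arclength functions converge uniformly on $\R$.

\smallskip
\emph{Step 2: the discs converge.} Fix $z$, and let $\psi_j\in M_j$ satisfy $\psi_j(0)=z$ and $\psi_j'(0)\to\chi_\infty\in\C$. We claim that there is $\psi\in M$ with $\psi(0)=z$ and $\psi'(0)=\chi_\infty$, and that
\be\label{sconv}
s_{j,\la}(\psi_j(\la))\longrightarrow s_\la(\psi(\la))\quad\mbox{in }L^1(\Sone).
\ee
Such a $\psi$ is unique, since $\chi$ is injective on the fibre. So it suffices to prove the claim along a subsequence.

Define $w_j$ and $W_j$ by (\ref{W}). Then $1/13\le|W_j|\le13$, and we may assume that $W_j\to W$ locally uniformly in $\D$. For every Laurent polynomial $P$ it follows that $P(W_j)\to P(W)$ weak$^*$ on $\Sone$. By Step 1, the distance from $W_j(\la)$ to $c_\la$ tends to zero for almost every $\la$. We shall use Walsh's theorem \cite{Wal}: on a Jordan curve which surrounds the origin, the Laurent polynomials are uniformly dense in the continuous functions.

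Given $\la_0\in\Sone$ and $\eta>0$, choose $P$ with $|P(v)-\bar v|<\eta$ for $v$ near $c_{\la_0}$. On an arc about $\la_0$ we then have $\limsup|P(W_j)-\overline W_j|\le\eta$ almost everywhere, and so $|P(W)-\overline W|\le\eta$. On this arc, any weak$^*$ limit of $|W_j|^2$ is within $13\eta$ of $WP(W)$, and hence within $26\eta$ of $|W|^2$. As $\la_0$ and $\eta$ are arbitrary, the $L^2$ norms converge. Thus $W_j\to W$ in $L^2(\Sone)$, and $W(\la)\in c_\la$ almost everywhere.

Next let $v_0\notin c_{\la_0}$ be non--zero, and choose $P$ with $|1-(v-v_0)P(v)|<\frac12$ near $c_{\la_0}$. The bounded holomorphic function $1-(W-v_0)P(W)$ has modulus at most $\frac12$ almost everywhere on an arc about $\la_0$. So $v_0$ is not a cluster value of $W$ at $\la_0$. The cluster set of the graph of $W$ therefore lies in the smooth totally real torus $\bigcup_\la\{\la\}\times c_\la$. By Chirka's theorem \cite{Ch}, a holomorphic disc with this property is smooth up to the boundary.

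The function $W$ has no zeros, and $W(0)\ne1$ because $\chi_\infty$ is finite. So $W$ corresponds to the required $\psi\in M$, and along a subsequence $\psi_j\to\psi$ almost everywhere on $\Sone$. Since $g_-$ is a proper embedding of $\R$, Step 1 shows that (\ref{sconv}) holds almost everywhere. Finally $w_j$ is bounded in $L^2(\Sone)$, because $|\im w_j|\le6R$ and $w_j(0)$ is bounded. By (\ref{arc}) and (\ref{trace}), the left hand side of (\ref{sconv}) is bounded in $L^2(\Sone)$. This proves the claim.

\smallskip
\emph{Step 3: the time parameters agree.} Fix $z$. The curves $\chi_j(z,\cdot)$ have speed $2$, so a subsequence converges locally uniformly. By Step 2 the limit has the form $\chi(z,t^*(t))$, with $t^*(0)=0$. The curve $\chi(z,\cdot)$ is properly embedded and has speed $2$, and length is lower semicontinuous. So $t^*$ is $1$--Lipschitz.

Put $\beta(\la,t)=1/|f(\la,z,t^*(t))|$ and $\nu_j=\beta\,|f_j(\la,z,t)|$ for $\la\in\Sone$. The $t$--derivative of $s_{j,\la}(\psi_j(\la))$ is $2|f_j|$, and $\beta$ is Lipschitz in $t$. Integrating by parts and using (\ref{sconv}), we get $\int_0^T\av{\nu_j}\,dt\to t^*(T)$ for $T>0$. But $\av{\log\nu_j}=0$, and therefore
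\[
0\le\int_0^T\av{\nu_j-1-\log\nu_j}\,dt\longrightarrow t^*(T)-T\le0 .
\]
Hence $t^*(T)=T$, and $\nu_j\to1$ in measure. The same argument applies to negative times.

The outcome does not depend on the subsequence chosen for this $z$. We conclude that $\chi_j\to\chi$ and $\tau_j\to\tau$ pointwise on $\C\times\R$, and that $|f_j|\to|f|$ locally in measure on $\Sone\times\C\times\R$.

\smallskip
\emph{Step 4: no energy is lost.} As in the proof of (a), let $(\phi_j,A_j)$ converge weakly to $(\tilde\phi,\tilde A)$, with $\phi_j\to\tilde\phi$ almost everywhere. By (\ref{dchi}),
\[
\p_t\chi_j=2e^{i\phi_j},\qquad\p_{\bar z}\chi_j=e^{i\phi_j}A_j .
\]
The functions $\chi_j$ are locally bounded, so in the limit $e^{i\tilde\phi}=e^{i\phi}$ and $\tilde A=A$. For almost every $z$ the functions $\tilde\phi$ and $\phi$ are continuous in $t$ and agree at $t=0$, so they are equal. Thus $v_j=(\p_t\phi_j,q_j)$ converges weakly to $v=(\phi_t,q)$.

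Regard $Q_j$ as a quadratic form in $v_j$, with coefficients determined by $|f_j|$ and $\phi_j$. By Proposition \ref{time}, $Q_j$ and $Q$ are at least $\frac12|\cdot|^2$. Replace $|f_j|$ by $\min(|f_j|,|f|)$ in $Q_j$. At the points where the resulting form is not at least $\frac14|\cdot|^2$, replace it by $\frac14|\cdot|^2$. This gives forms $P_j$ with
\[
\tfrac14|\cdot|^2\le P_j\le Q_j .
\]
They are locally uniformly bounded, and by Step 3 they converge to $Q$ locally in measure.

Let $\rho\ge0$ be continuous, compactly supported and equal to $1$ on $[-T-C_0,T+C_0]$. All the integrands below are supported in a fixed compact set. By (\ref{flux}),
\begin{align*}
\frac14\int_{|t|\le T}|v_j-v|^2\,dV&\le\int\rho(\tau_j)P_j(v_j-v)\,dV\\
&\le E_j\int\rho-2\int\rho(\tau_j)P_j(v_j,v)\,dV+\int\rho(\tau_j)P_j(v)\,dV .
\end{align*}
The right hand side tends to $(E-2E+E)\int\rho=0$. So $\p_t\phi_j\to\phi_t$ and $\p_tA_j=iq_j\to A_t$ in $L^2(\C\times[-T,T])$. The data converge in $L^2$, and part (b) follows.

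\subsubsection*{Generic well--posedness}
Give $\Y$ a complete metric. Let $\X^*$ be the set of those $d\in\X$ for which the diameter of $S(U\cap\X^\infty)$ tends to zero as the neighbourhood $U$ shrinks to $d$. This is a $G_\delta$ set. By (b) it contains $\X^\infty$, so it is dense. For $d\in\X^*$, all smooth solutions whose data tend to $d$ converge strongly to one limit $S(d)$.

Given $T$ and $\eta>0$, there is an open neighbourhood $U$ of $d$ such that $S(U\cap\X^\infty)$ lies within $\eta$ of $S(d)$ in $H^1([-T,T];L^2)$. Closed balls are weakly closed, so the same holds for every limit solution with data in $U$. This proves (c), and completes the proof of Theorem \ref{main}. \hfill$\Box$

\end{document}
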